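\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diam}{diam}
\newcommand{\DL}{\diff^{\mathrm{DL}}}
\newcommand{\DLloc}{\diff^{\mathrm{DL}}_{\mathrm{loc}}}
\newcommand{\leb}{\mathrm{Leb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\loc}[1]{\mathord{\downarrow}_{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremain}{Theorem}
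\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\begin{document}

\title[Stable ergodicity without quasi-conformality]{Stable ergodicity of expanding actions:\\ Sullivan's theorem without quasi-conformality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a group of diffeomorphisms act on a closed manifold of any dimension, and suppose that every point is expanded by some element. We prove that the action is stably ergodic if and only if it is topologically transitive. This removes the quasi-conformality hypothesis from a theorem of Fakhari, Nassiri and Rajabzadeh. The only regularity needed beyond $C^1$ is that the Jacobians have modulus of continuity $o(1/\log(1/t))$. We show that this cannot be relaxed to $O(1/\log(1/t))$, even on the circle. We also show that, from dimension two on, exponential expansion at almost every point is not enough, even for finitely generated minimal analytic actions. The main step is a martingale argument showing that the usual covering property of a blender already implies stable local ergodicity.
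\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a semigroup $G$ of $C^1$ diffeomorphisms of a closed Riemannian manifold $M$. A measurable set $S$ is \emph{invariant} if $g(S)\subseteq S$ modulo a Lebesgue null set for each $g\in G$, and the action is \emph{ergodic} if all invariant sets are null or conull. No invariant measure is assumed. As in \cite{FNR}, the action is \emph{stably ergodic} if $G$ has a finite subset all of whose $C^1$-small perturbations, within the regularity class under consideration, generate ergodic semigroups. We call $G$ \emph{locally expanding} if
\[
\text{for every }x\in M\text{ there is }g\in G\text{ with }m(D_xg)>1,
\]
where $m(D)=\|D^{-1}\|^{-1}$ is the co-norm. On the circle, the expansion strategy of Sullivan gives the following result \cite{SS,Nav}.

\begin{theorem}[Sullivan]\label{thm:sullivan}
A minimal, locally expanding group of $C^{1+\alpha}$ circle diffeomorphisms is ergodic.
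\end{theorem}

The proof magnifies small balls around a density point of an invariant set. In higher dimensions the image of a ball may be very thin, and the known extensions add a hypothesis to deal with this. The maps are conformal in \cite{DK,BFMS} and in \cite[Theorem C]{BF}, and a Markov partition is assumed in \cite{EGZ}. Neither assumption is open. The first stable result in higher dimensions is due to Fakhari, Nassiri and Rajabzadeh \cite[Theorem A]{FNR}. They prove that a minimal group of $C^{1+\alpha}$ diffeomorphisms is stably ergodic if, for each unit tangent vector $(x,v)$, some element $g$ satisfies
\begin{equation}\label{eq:FNR}
m(D_xg)>1\qquad\text{and}\qquad \|D_xg|_{v^\perp}\|<|\det D_xg|^{1/\dim M}.
\end{equation}
The second inequality produces quasi-conformal orbit-branches, along which balls remain round. Recent work on random walks, such as \cite{DDZ,BZ}, uses expansion on average in or near the conservative regime. That setting is different from ours, since a locally expanding group preserves no volume form.

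We show that the second inequality in \eqref{eq:FNR} can be dropped, and we weaken minimality and regularity as well. Call a function \emph{Dini--Lipschitz} if it has a modulus of continuity $o(1/\log(1/t))$ as $t\to0$, and \emph{log-H\"older} if it has one that is $O(1/\log(1/t))$. Let $\DL(M)$ be the group of $C^1$ diffeomorphisms whose Jacobian is Dini--Lipschitz, with the $C^1$ topology. It contains $\diff^{1+\alpha}(M)$ for every $\alpha>0$.

\begin{theoremain}\label{thm:main}
Let $M$ be a closed manifold and let $G\subseteq\DL(M)$ be a locally expanding group. The following are equivalent.
\begin{itemize}
\item[(i)] The action is topologically transitive.
\item[(ii)] The action is ergodic.
\item[(iii)] The action is stably ergodic in $\DL(M)$.
\end{itemize}
In particular, they hold if the action is minimal. Whether or not they hold, there are finitely many ergodic components, each of which is open modulo a null set.
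\end{theoremain}

Theorem \ref{thm:semigroup} is a version for semigroups. The next two results concern the sharpness of the hypotheses.

For a finitely generated group with word length $\|\cdot\|$, put
\[
\lambda_{\exp}(x):=\limsup_{n\to\infty}\frac1n\max_{\|g\|\le n}\log m(D_xg).
\]
Hurder proved that a finitely generated minimal group of $C^{1+\alpha}$ circle diffeomorphisms is ergodic if $\lambda_{\exp}>0$ almost everywhere (see \cite[\S1.1]{DKN}). It is natural to hope for the same strengthening of Theorem \ref{thm:main}. One might also hope that different directions could be expanded by different elements. Both statements are false in every dimension above one.

\begin{theoremain}\label{thm:ae}
For each $d\ge2$ there is a finitely generated group $G$ of real-analytic diffeomorphisms of $\T^d$ whose action is minimal and not ergodic, although
\begin{itemize}
\item[(a)] $\lambda_{\exp}(x)>0$ for almost every $x$;
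\item[(b)] for every unit tangent vector $(x,v)$ there is $g\in G$ with $|D_xg(v)|>1$.
\end{itemize}
\end{theoremain}

The group is a twisted version of Mihailova's fibre product \cite{Mih}. Finitely generated minimal non-ergodic analytic actions were already known, for instance on the boundary of complex hyperbolic space (see \cite[\S1]{DH}). The point here is that (a) and (b) hold.

Quas \cite{Quas} showed that $C^1$ expanding maps need not be ergodic. For group actions we locate the threshold: the $o$ in Theorem \ref{thm:main} cannot be replaced by $O$.

\begin{theoremain}\label{thm:regularity}
There is a finitely generated group of $C^1$ circle diffeomorphisms with log-H\"older derivatives whose action is minimal and locally expanding, but not ergodic.
\end{theoremain}

Products of this action give examples on every torus. The construction transfers to a surface group the mechanism behind Bowen's fat Cantor set \cite{Bow} and Hofbauer's potentials \cite{Hof}.

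Here are two applications in which \eqref{eq:FNR} is not available.

\begin{corollarymain}\label{cor:applications}
\textup{(a)} Let $H$ be a connected semisimple Lie group with finite centre and no compact factors, and let $Q$ be a proper parabolic subgroup. Every cocompact lattice in $H$ acts stably ergodically on $H/Q$.

\textup{(b)} For $d\ge2$ there is a stably ergodic finitely generated semigroup of $C^\infty$ diffeomorphisms of $\T^d$ that has no quasi-conformal orbit-branch at any point. This remains so after $C^1$-small perturbations of the generators.
\end{corollarymain}

In (a) the perturbed maps need not satisfy the relations of the lattice. The statement includes cocompact Kleinian groups, which are conformal and so violate \eqref{eq:FNR}. Part (b) answers \cite[Question 7.4]{FNR} affirmatively.

\subsection{Expanding blenders}
The positive results come from a local statement. Let $\DLloc(M)$ be the set of $C^1$ diffeomorphisms between open subsets of $M$ whose Jacobian is Dini--Lipschitz on compact sets. Here $M$ need not be compact.

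\begin{definition}
Let $V\subseteq M$ be a nonempty open set with compact closure and let $\cF\subseteq\DLloc(M)$. The pair $(V,\cF)$ is an \emph{expanding blender} if for every $x\in\overline V$ there is $f\in\cF$ with $f(x)\in V$ and $m(D_xf)>1$.
\end{definition}

This is the covering property behind the blenders of Bonatti and D\'iaz \cite{BD} and the robustly minimal actions of \cite{HN}. A quasi-conformal blender, in the sense of \cite{FNR}, satisfies a covering property in a bundle of frames, which projects to this one. So the next theorem contains \cite[Theorem F]{FNR}.

\begin{theoremain}\label{thm:blender}
Let $(V,\cF)$ be an expanding blender. There is $r>0$ such that every $\cF\loc V$-invariant subset of $V$ of positive measure contains a ball of radius $r$, modulo a null set. Moreover, $\cF$ has a finite subfamily all of whose $C^1$-small perturbations in $\DLloc(M)$ have this property, with the same $r$.
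\end{theoremain}

The proof uses neither density points nor the shape of iterated balls. We choose the maps at random, with probabilities given by a partition of unity, as for the position dependent random maps of \cite{GB}. At each step we also draw a random threshold that absorbs the Jacobian. Given these choices, the current point is exactly uniformly distributed on an open set $Y_n$. The martingale convergence theorem shows that an invariant set containing the starting point fills almost all of $Y_n$ for large $n$. It remains to see that $Y_n$ contains a ball of fixed radius infinitely often, and this is a recurrence problem for a process on the integers.

Two ideas here have precedents. Invariant sets of piecewise expanding maps are known to contain balls when the effect of the discontinuities is suitably controlled \cite{Sau,Liv}. In our setting, randomization provides that control for free. The use of regeneration times to go beyond bounded distortion follows Berbee \cite{Ber}.

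\medskip
\noindent\textbf{Organization.}
Section \ref{sec:def} fixes notation. Theorem \ref{thm:blender} is proved in Section \ref{sec:blender}, and Theorem \ref{thm:main} and Corollary \ref{cor:applications} in Section \ref{sec:global}. Section \ref{sec:examples} contains the examples of Theorems \ref{thm:ae} and \ref{thm:regularity}. Section \ref{sec:questions} states what remains open.

\section{Preliminary definitions and notations}\label{sec:def}

We write $\leb$ for Riemannian volume, $B(x,r)$ for an open ball, and $Jf=|\det Df|$. ``Mod $0$'' means up to a Lebesgue null set. An action is \emph{topologically transitive} if for all nonempty open sets $U,U'$ some element $g$ satisfies $g(U)\cap U'\ne\emptyset$. Since $C^1$ diffeomorphisms are locally bi-Lipschitz, compositions and inverses of maps with Dini--Lipschitz Jacobian again have Dini--Lipschitz Jacobian.

\subsection{Localized dynamics}
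For a locally defined map, $f(E)$ means $f(E\cap\Dom f)$. A measurable set $S\subseteq V$ is \emph{$\cF\loc V$-invariant} if $f(S)\cap V\subseteq S$ mod $0$ for all $f\in\cF$. A \emph{$C^1$-small perturbation} of $f$ is a map that is defined and $C^1$-close to $f$ on a sufficiently large compact subset of $\Dom f$.

\begin{lemma}\label{lem:data}
Let $(V,\cF)$ be an expanding blender. There are maps $f_1,\dots,f_k\in\cF$, open sets $U_i$ that cover $\overline V$ and have compact closure in $\Dom f_i$, open sets $W_i\subseteq V$, and numbers $\lambda\in(0,1)$ and $r>0$, such that
\begin{itemize}
\item[(a)] $f_i^{-1}$ is defined and $\lambda$-Lipschitz on $W_i$;
\item[(b)] $B(f_i(x),r/\lambda)\subseteq W_i$ for all $x\in U_i$.
\end{itemize}
The same sets and numbers work for all $C^1$-small perturbations of $f_1,\dots,f_k$.
\end{lemma}

\begin{proof}
Given $z\in\overline V$, take $f\in\cF$ with $f(z)\in V$ and $m(D_zf)>1$. Take a small geodesically convex ball $W$ around $f(z)$, with $\overline W\subseteq V$, such that $f^{-1}$ is defined and $\|Df^{-1}\|<1$ on $\overline W$. Take a small ball $U$ around $z$ with $f(\overline U)\subseteq W$. Finitely many of these balls $U$ cover $\overline V$. Choose $\lambda<1$ larger than the corresponding maxima of $\|Df^{-1}\|$, and then choose $r$ small. All the conditions used are open in the $C^1$ topology.
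\end{proof}

It follows from (a) and (b) that
\begin{equation}\label{eq:growth}
B(f_i(x),s/\lambda)\subseteq V\cap f_i(B(x,s))\qquad\text{for }x\in U_i\text{ and }0<s\le r.
\end{equation}

\section{Expanding blenders}\label{sec:blender}

This section proves Theorem \ref{thm:blender}. We use only the conclusions of Lemma \ref{lem:data} and the regularity of the Jacobians. The stability assertion therefore needs no separate argument.

\subsection{A random orbit-branch}
Choose smooth functions $p_i\ge0$ with compact support in $U_i$ and $\sum_ip_i=1$ on $\overline V$. Put $a_i:=p_i/Jf_i$, extended by zero outside $U_i$. The functions $a_i$ have a common nondecreasing modulus of continuity $\omega$ with
\begin{equation}\label{eq:DL}
\omega(t)\log(1/t)\longrightarrow0\qquad(t\to0).
\end{equation}

Let $x_0$ be uniformly distributed in $V$. Given the process up to time $n-1$, draw $(i_n,t_n)\in\{1,\dots,k\}\times(0,\infty)$ with density
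\begin{equation}\label{eq:density}
(i,t)\longmapsto Jf_i(x_{n-1})\,\one\{t<a_i(x_{n-1})\}
\end{equation}
with respect to the product of counting measure and Lebesgue measure. The total mass is $\sum_ip_i(x_{n-1})=1$. Put $x_n:=f_{i_n}(x_{n-1})$, which lies in $W_{i_n}\subseteq V$.

Let $\cA_n$ be the $\sigma$-algebra generated by $(i_j,t_j)_{j\le n}$, and let $\cG_n$ be generated by $\cA_n$ and $x_0$. Define
\[
Y_0:=V,\qquad Y_n:=f_{i_n}\big(Y_{n-1}\cap\{a_{i_n}>t_n\}\big).
\]
Then $Y_n$ is an open subset of $V$ that contains $x_n$ and depends only on $(i_j,t_j)_{j\le n}$.

\begin{lemma}\label{lem:uniform}
Conditionally on $\cA_n$, the point $x_n$ is uniformly distributed in $Y_n$. Moreover, $x_0$ is measurable with respect to $\bigvee_n\cA_n$.
\end{lemma}

\begin{proof}
The joint density of $(x_0,i_1,t_1,\dots,i_n,t_n)$ is
\[
\frac{\one_V(x_0)}{\leb(V)}\prod_{j=1}^nJf_{i_j}(x_{j-1})\,\one\{t_j<a_{i_j}(x_{j-1})\}.
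\]
For fixed indices, the product of the Jacobians is the Jacobian of the injective map $x_0\mapsto x_n$. The indicators say exactly that $x_n\in Y_n$. So the joint density of $(x_n,i_1,t_1,\dots,i_n,t_n)$ is $\one_{Y_n}(x_n)/\leb(V)$, which proves the first claim.

By Lemma \ref{lem:data}(a), two trajectories with the same $i_1,\dots,i_n$ start at distance at most $\lambda^n\max_i\diam W_i$. Thus $x_0$ is a limit of $\cA_n$-measurable random variables.
\end{proof}

\subsection{Recurrence to a fixed scale}

\begin{lemma}\label{lem:recurrence}
There is $\rho\in(0,r]$ such that, almost surely, $B(x_n,\rho)\subseteq Y_n$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Let $J$ be an upper bound for all the $Jf_i|_{U_i}$, and write $\rho_j:=\rho\lambda^j$. If $\rho\le\lambda$, then $\log(1/\rho_j)\ge(j+1)\log(1/\lambda)$. By \eqref{eq:DL} we can therefore fix $\rho\le r$ so small that
\[
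kJ\,\omega(\rho_j)\le\frac1{2(j+1)}\qquad\text{for all }j\ge1.
\]
Define the following $\cG_n$-measurable integers:
\begin{align*}
Z_n&:=\min\{j\ge0: B(x_n,\rho_j)\subseteq Y_n\},\\
R_n&:=\min\{j\ge0: B(x_{n-1},\rho_{j+1})\subseteq\{a_{i_n}>t_n\}\}.
\end{align*}
We must show that $Z_n=0$ infinitely often.

If $j=\max(Z_{n-1}-1,R_n)$, then $B(x_{n-1},\rho_{j+1})\subseteq Y_{n-1}\cap\{a_{i_n}>t_n\}$. By \eqref{eq:growth}, this gives $B(x_n,\rho_j)\subseteq Y_n$. Hence
\begin{equation}\label{eq:recursion}
Z_n\le\max(Z_{n-1}-1,R_n).
\end{equation}
If $R_n\ge j\ge1$, then $a_{i_n}\le t_n$ somewhere in $B(x_{n-1},\rho_j)$. So $t_n$ lies within $\omega(\rho_j)$ of $a_{i_n}(x_{n-1})$, and \eqref{eq:density} yields
\begin{equation}\label{eq:tail}
\PP(R_n\ge j\mid\cG_{n-1})\le kJ\,\omega(\rho_j)\le\frac1{2(j+1)}.
\end{equation}

Let $h(z):=\sum_{j=1}^z1/j$, with $h(0)=0$. On the event $\{Z_{n-1}=z\}$, where $z\ge1$, inequality \eqref{eq:recursion} gives
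\[
h(Z_n)\le h(z)-\frac1z+\sum_{j\ge z}\frac{\one\{R_n\ge j\}}j.
\]
By \eqref{eq:tail}, on this event
\[
\EE\big(h(Z_n)\mid\cG_{n-1}\big)\le h(z)-\frac1z+\sum_{j\ge z}\frac1{2j(j+1)}=h(z)-\frac1{2z}.
\]
Fix $N$, and let $\tau\le\infty$ be the first $n\ge N$ with $Z_n=0$. Conditionally on $\cG_N$, the sequence
\[
h(Z_{n\wedge\tau})+\sum_{N\le j<n\wedge\tau}\frac1{2Z_j},\qquad n\ge N,
\]
is a nonnegative supermartingale, so it is almost surely bounded. On $\{\tau=\infty\}$, boundedness would mean both that $(Z_n)$ is bounded and that $\sum_j 1/Z_j$ converges, which is impossible. Hence $\tau<\infty$ almost surely, for every $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:blender}}
Let $S\subseteq V$ be invariant under $\{f_1,\dots,f_k\}\loc V$, with $\leb(S)>0$. There are only countably many words in the $f_i$, and these maps and their inverses preserve null sets. So, almost surely, $x_0\in S$ implies $x_n\in S$ for all $n$. By Lemma \ref{lem:uniform},
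\[
\frac{\leb(Y_n\setminus S)}{\leb(V)}\le\frac{\leb(Y_n\setminus S)}{\leb(Y_n)}
=\PP(x_n\notin S\mid\cA_n)\le\PP(x_0\notin S\mid\cA_n).
\]
By the second part of that lemma and the martingale convergence theorem, the right side converges almost surely to $\one\{x_0\notin S\}$.

The event $\{x_0\in S\}$ has positive probability. By Lemma \ref{lem:recurrence}, there is therefore a trajectory along a subsequence of which
\[
\leb(B(x_n,\rho)\setminus S)\longrightarrow0.
\]
If $y\in\overline V$ is an accumulation point of that subsequence, then $B(y,\rho/2)\subseteq S$ mod $0$.

The number $\rho$ depends on $\omega$, but this dependence is easily removed. Suppose that $B(y,s)\subseteq S$ mod $0$, with $y\in\overline V$ and $s\le r$, and choose $i$ with $y\in U_i$. By \eqref{eq:growth} and invariance, $B(f_i(y),s/\lambda)\subseteq S$ mod $0$. After finitely many such steps the radius is at least $r$. \qed

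\section{Stably ergodic actions on manifolds}\label{sec:global}

If $M$ is closed and $G\subseteq\DL(M)$ is locally expanding, then $(M,G)$ is an expanding blender. Let $\cF_0\subseteq G$ and $r>0$ be the finite family and the radius given by Theorem \ref{thm:blender}. Cover $M$ by finitely many balls $B_1,\dots,B_l$ of radius $r/2$. Each ball of radius $r$ contains one of them, so the following holds.
\begin{itemize}
\item[$(*)$] A set of positive measure that is invariant under a $C^1$-small perturbation of $\cF_0$ in $\DL(M)$ contains some $B_i$ mod $0$.
\end{itemize}
We will also use that $g(S)\subseteq S$ mod $0$ if and only if $g^{-1}(M\setminus S)\subseteq M\setminus S$ mod $0$.

\subsection{Proof of Theorem \ref{thm:main}}
Clearly (iii) implies (ii). If (ii) holds, the orbit of a nonempty open set is conull and hence dense, which gives (i).

Assume (i). For all $i,j$ choose $g_{ij}\in G$ with $g_{ij}(B_i)\cap B_j\ne\emptyset$. Let $\tilde\cF\subseteq\DL(M)$ be a $C^1$-small perturbation of
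\[
\cF:=\cF_0\cup\cF_0^{-1}\cup\{g_{ij}\}.
\]
Suppose that $S$ is $\tilde\cF$-invariant and is neither null nor conull. Its complement is invariant under $\tilde\cF^{-1}$. Both $\tilde\cF$ and $\tilde\cF^{-1}$ contain a small perturbation of $\cF_0$. By $(*)$, there are $i,j$ with $B_i\subseteq S$ and $B_j\subseteq M\setminus S$ mod $0$. The open set $\tilde g_{ij}(B_i)\cap B_j$ is nonempty if the perturbation is small, and it is contained mod $0$ in both $S$ and its complement. This contradiction proves (iii).

For the last assertion, $(*)$ shows that there are at most $l$ pairwise disjoint invariant sets of positive measure. A partition of $M$ into a maximal number of such sets is the ergodic decomposition. Given an invariant set $S$, let $O$ be the union of all open sets contained in $S$ mod $0$. Then $O\subseteq S$ mod $0$, and $O$ is invariant. As $G$ is a group, $S\setminus O$ is invariant too. It contains no ball mod $0$, so it is null by $(*)$. \qed

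\subsection{Semigroups}
The next statement removes conformality from \cite[Theorem B]{BFMS} and makes the conclusion stable.

\begin{theorem}\label{thm:semigroup}
Let $M$ be closed and let $G\subseteq\DL(M)$ be a locally expanding semigroup such that $G^{-1}$ acts minimally. Then $G$ and $G^{-1}$ are stably ergodic in $\DL(M)$.
\end{theorem}

\begin{proof}
Minimality of $G^{-1}$ gives $\bigcup_{g\in G}g(B_i)=M$ for each $i$. By compactness, a finite set $\cF_1\subseteq G$ satisfies $\bigcup_{g\in\cF_1}g(B_i)=M$ for all $i$, and this persists under small perturbations. By $(*)$, every small perturbation of $\cF_0\cup\cF_1$ generates an ergodic semigroup. The claim for $G^{-1}$ follows by taking complements.
\end{proof}

\subsection{Proof of Corollary \ref{cor:applications}}
(a) A cocompact lattice $\Gamma$ acts minimally on $H/Q$ by \cite[Lemma 8.5]{Mos}. It is also locally expanding (cf.\ \cite{KKL}), as the following argument shows. Choose $a\in Q$ such that all eigenvalues of its derivative at the fixed point $eQ$ have modulus greater than one. Given $x=uQ$, write $a^nu^{-1}=c_n\gamma_n$ with $\gamma_n\in\Gamma$ and $c_n$ in a fixed compact set. Then $m(D_x\gamma_n)\to\infty$. Now apply Theorem \ref{thm:main}.

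(b) Recall that the branch at $x$ given by generators $g_1,g_2,\dots$ is quasi-conformal if $\|D_n\|/m(D_n)$ is bounded, where $D_n=D_x(g_n\circ\dots\circ g_1)$. Let $A\in\mathrm{SL}(d,\Z)$ have positive entries, for example $A_{ij}=\min(i,j)$. Let $\varphi$ be a smooth circle diffeomorphism with $\varphi'(0)\,m(A)>1$, and put $f:=A\circ(\varphi\times\dots\times\varphi)$. Then $m(D_0f)>1$, and all entries of $Df$ are everywhere positive.

Let $G$ be the semigroup generated by the maps $x\mapsto f(x+u)+v$, for $u,v\in\T^d$. It is locally expanding, and every orbit of $G^{-1}$ is the whole torus. By Theorem \ref{thm:semigroup}, some finite set $\cF\subseteq G$ generates a stably ergodic semigroup.

The entries of the derivatives of the elements of $\cF$, and of their small perturbations, lie in a compact subset of $(0,\infty)$. Such matrices uniformly contract the Hilbert metric of the positive cone. So, along any branch, the angular diameter of the image of that cone under $D_n$ tends to zero. This forces $\|D_n\|/m(D_n)\to\infty$. \qed

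\section{Minimal actions that are not ergodic}\label{sec:examples}

Both examples start from a closed hyperbolic surface $\Sigma=\Gamma\backslash\HH$ of genus three, with $\Gamma\subseteq\mathrm{PSL}(2,\R)$. Fix $o\in\HH$ and a bounded Borel fundamental domain $D$ containing $o$. We call the translates of $D$ \emph{tiles}. We give $\Sone=\partial\HH$ the visual metric from $o$.

For $p\in\HH$ and $\xi\in\Sone$, let $t\mapsto p^\xi_t$ be the unit speed geodesic that is at $p$ at time $0$ and tends to $\xi$. Put $\beta_\xi(p,q):=\lim_{z\to\xi}(d(p,z)-d(q,z))$. Then
\begin{equation}\label{eq:derivative}
\log\gamma'(\xi)=\beta_\xi(o,\gamma^{-1}o)\ge t-d(o^\xi_t,\gamma^{-1}o)\qquad(\gamma\in\Gamma,\ t\ge0).
\end{equation}
The letter $K$ denotes positive constants that may change from line to line.

\subsection{Proof of Theorem \ref{thm:ae}}
It suffices to treat $d=2$, since one can then take the product with the action of $\Gamma^{d-2}$ on $\T^{d-2}$.

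Let $F$ be the free group of rank three, with word length $|\cdot|$. Choose a surjective homomorphism $\pi:\Gamma\to F$ and a homomorphism $\sigma:F\to\Gamma$ with $\pi\sigma=\mathrm{id}$. The kernel $N$ of $\pi$ is a nontrivial normal subgroup, so it acts minimally on $\Sone$. Since $\Gamma/N$ is not amenable, Brooks' theorem \cite{Bro,CDS} says that the critical exponent of $N$ is less than one. That is, for some $\delta_0<1$,
\begin{equation}\label{eq:brooks}
\#\{\nu\in N:d(o,\nu o)\le R\}\le Ke^{\delta_0R}\qquad(R\ge0).
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{Rates of escape.}
Define $\gamma_n(\xi)\in\Gamma$ by $o_n^\xi\in\gamma_n(\xi)D$, and put $w_n(\xi):=\pi(\gamma_n(\xi))$. For each $\theta\in\mathrm{Aut}(F)$, the limits
\[
\ell(\theta):=\lim_n\frac{|\theta w_n(\xi)|}n,\qquad \ell_0:=\lim_n\frac{d(o_n^\xi,No)}n
\]
exist and are constant for almost every $\xi$. This follows from Kingman's theorem for the time-one map of the geodesic flow of $\Sigma$, which is ergodic for Liouville measure. The cocycles are, respectively, the length of the image under $\theta\pi$ of the element joining the initial and final tiles of a lifted orbit segment, and the distance $\Delta_n$ in $N\backslash\HH$ between its endpoints. The limits depend only on the forward endpoint of the lifted geodesic.

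\begin{lemma}\label{lem:rates}
We have $\ell_0<1$ and $\ell(\mathrm{id})>0$. Moreover, there is $\theta\in\mathrm{Aut}(F)$ with $\theta^2=\mathrm{id}$ and $\ell(\theta)>\ell(\mathrm{id})$.
\end{lemma}

\begin{proof}
The function $\Delta_n$ is continuous and at most $n$. It is bounded, independently of $n$, along a closed geodesic of $N\backslash\HH$. So $\int\Delta_n<n$ for large $n$, and $\ell_0=\inf_n\frac1n\int\Delta_n<1$.

If $|w_n(\xi)|\le\varepsilon n$, then $\gamma_n(\xi)=\nu\,\sigma(w)$, where $|w|\le\varepsilon n$, $\nu\in N$ and $d(o,\nu o)\le(1+K\varepsilon)n+K$. By \eqref{eq:brooks} there are at most $Ke^{(\delta_0+K\varepsilon)n}$ such elements. Each of them equals $\gamma_n(\xi)$ on a set of measure at most $Ke^{-n}$. For small $\varepsilon$, the Borel--Cantelli lemma gives $\ell(\mathrm{id})\ge\varepsilon$.

There are $30$ reduced words $xy$ of length two in $F$. For each of them choose a generator $z$ with $x,y\ne z^{\pm1}$. Let $\theta_{xy}$ send $x$ to $xz^{31}$, send $z$ to $z^{-1}$, and fix the third generator. This is an involution. Write a reduced word as $w=z^{e_0}u_1z^{e_1}\cdots u_jz^{e_j}$, with letters $u_i\ne z^{\pm1}$. Then $\theta_{xy}w$ has the same form, with $e_i$ replaced, for $0<i<j$, by
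\[
-e_i+31\big(\one\{u_i=x\}-\one\{u_{i+1}=x^{-1}\}\big).
\]
When $u_{i+1}=u_i^{-1}$ this equals $-e_i\ne0$, so the new word is reduced. Each occurrence of $xy$ in $w$ produces an exponent $31$. Therefore $\sum_{xy}|\theta_{xy}w|\ge31(|w|-1)$. Hence $\sum_{xy}\ell(\theta_{xy})\ge31\,\ell(\mathrm{id})$, and one of the $30$ terms exceeds $\ell(\mathrm{id})$.
\end{proof}

\noindent\textbf{Step 2.} \emph{The group and its expansion.}
Fix such an involution $\theta$, and let
\[
G:=\{(\alpha_1,\alpha_2)\in\Gamma\times\Gamma:\pi(\alpha_1)=\theta\pi(\alpha_2)\}
\]
act on $\T^2=\Sone\times\Sone$. It contains $N\times N$, so the action is minimal. The formulas
\[
\iota_1(\gamma):=(\gamma,\sigma\theta\pi\gamma),\qquad\iota_2(\gamma):=(\sigma\theta\pi\gamma,\gamma)
\]
define homomorphisms $\Gamma\to G$. On $N$ they restrict to the inclusions of the two factors of $N\times N$. Their images generate $G$, because $(\alpha_1,\alpha_2)\iota_1(\alpha_1)^{-1}\in\iota_2(N)$. So $G$ is finitely generated, and
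\[
\|(\nu_1,\nu_2)\|\le K\big(1+d(o,\nu_1o)+d(o,\nu_2o)\big)\qquad(\nu_1,\nu_2\in N).
\]

Fix $\ell_1\in(\ell_0,1)$. For almost every $(\xi_1,\xi_2)$ and all large $n$, there are $\nu_j\in N$ with $d(o_n^{\xi_j},\nu_j^{-1}o)\le\ell_1n$. The element $(\nu_1,\nu_2)$ has word length at most $Kn$. By \eqref{eq:derivative}, its co-norm at $(\xi_1,\xi_2)$ is at least $e^{(1-\ell_1)n}$. This proves (a).

If $v=(v_1,v_2)$ is tangent at any point $(\xi_1,\xi_2)$ and $v_j\ne0$, then $\iota_j(\gamma_n(\xi_j)^{-1})$ multiplies the length of $v_j$ by at least $e^{n-K}$. This proves (b).

\medskip\noindent\textbf{Step 3.} \emph{An invariant function.}
For almost every $\xi$, the sequence $w_n(\xi)$ has bounded steps and goes to infinity in the Cayley tree of $F$. So it converges to an end $b(\xi)\in\partial F$. The map $b$ is measurable, and $b(\gamma\xi)=\pi(\gamma)b(\xi)$.

The fibres of $b$ are null. Indeed, the set $\{(\xi,\xi'):b(\xi)=b(\xi')\}$ is invariant under the diagonal action of $\Gamma$, which is ergodic by Hopf's theorem. If this set were conull, $b$ would be essentially constant and $F$ would fix an end, which it does not.

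Every initial subword of $b(\xi)$ is within bounded distance of some $w_n(\xi)$. Since $\ell(\theta)>\ell(\mathrm{id})$, for almost every $\xi$ we get
\begin{equation}\label{eq:asymmetry}
|\theta u|-|u|\longrightarrow+\infty\quad\text{as }u\to b(\xi)\text{ through initial subwords.}
\end{equation}

The automorphism $\theta$ is a quasi-isometry of the tree and extends to $\partial F$. To $(\xi_1,\xi_2)$ associate the ends $\zeta_1:=b(\xi_1)$ and $\zeta_2:=\theta b(\xi_2)$, which are almost surely distinct. An element $(\alpha_1,\alpha_2)\in G$ translates both ends by $\pi(\alpha_1)$. Let $h_\zeta(u):=\lim_{z\to\zeta}(|u^{-1}z|-|z|)$. On the vertices of the geodesic line joining $\zeta_1$ and $\zeta_2$, consider
\[
\Phi(u):=h_{\zeta_1}(u)+h_{\theta\zeta_2}(\theta u).
\]
Translating $u,\zeta_1,\zeta_2$ by the same element of $F$ changes $\Phi$ by a constant independent of $u$.

As $u\to\zeta_1$, we have $\Phi(u)=|\theta u|-|u|+O(1)$. As $u\to\zeta_2$, the Morse lemma puts $\theta u$ within bounded distance of an initial subword $u'$ of $\theta\zeta_2=b(\xi_2)$. Then $\Phi(u)=|u|-|u'|+O(1)=|\theta u'|-|u'|+O(1)$. By \eqref{eq:asymmetry}, $\Phi$ tends to $+\infty$ at both ends of the line.

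So $\Phi$ attains its minimum at finitely many vertices. Let $u_*$ be the one closest to $\zeta_1$. Then $(\xi_1,\xi_2)\mapsto u_*^{-1}\zeta_1$ is a measurable $G$-invariant map into $\partial F$. If it were essentially constant, $b$ would essentially take countably many values, although its fibres are null. Hence $G$ is not ergodic. \qed

\subsection{Proof of Theorem \ref{thm:regularity}}
We construct a non-ergodic $\Gamma$-quasi-invariant measure on $\Sone$ with log-H\"older Radon--Nikodym derivatives, and then use it as arc length.

Using Fenchel--Nielsen coordinates, choose $\Sigma$ to contain two disjoint isometric compact pairs of pants $P_+$ and $P_-$ with geodesic boundary. Let $\cC_\pm$ be the set of components of the preimage of $P_\pm$ in $\HH$, and let $\cC:=\cC_+\cup\cC_-$. Each $C\in\cC$ is closed and convex, and its stabilizer $\Gamma_C$ acts cocompactly on it. Take $o$ outside all these sets. Choose $\varepsilon\in(0,1)$ so that their open $\varepsilon$-neighbourhoods $C^\varepsilon$ are at distance at least $\varepsilon$ from each other and from $o$. The sets $C^\varepsilon$ are convex, and the ideal boundaries $\Lambda_C$ of the sets $C$ are pairwise disjoint.

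The groups $\Gamma_C$ are convex cocompact and have the same critical exponent $\delta>0$. We use two facts from \cite{Sul}. First, an orbit of $\Gamma_C$ has at most $Ke^{\delta R}$ points within distance $R$ of one of its points in $C$. Second, there are nonzero finite non-atomic Patterson--Sullivan measures $\nu_p^C$ on $\Lambda_C$, for $p\in\HH$, with
\[
\gamma_*\nu^C_p=\nu^{\gamma C}_{\gamma p}\quad(\gamma\in\Gamma),\qquad \frac{d\nu^C_q}{d\nu^C_p}(\xi)=e^{\delta\beta_\xi(p,q)}.
\]

\medskip\noindent\textbf{Step 1.} \emph{A potential.}
For a large constant $L$, to be chosen in Step 2, put
\begin{gather*}
\chi_C(p):=\max\{0,1-d(p,C)/\varepsilon\},\qquad \tau_C(p,\xi):=\int_0^\infty\chi_C(p_t^\xi)\,dt\in[0,\infty],\\
\psi_C(p,\xi):=\frac{\chi_C(p)}{1+\tau_C(p,\xi)},\qquad
\phi(p,\xi):=L\Big(1-\sum_C\chi_C(p)\Big)+2\sum_C\psi_C(p,\xi).
\end{gather*}
Each sum has at most one nonzero term, and $\phi$ is bounded, nonnegative and $\Gamma$-invariant. Since $\frac d{dt}\tau_C(p_t^\xi,\xi)=-\chi_C(p_t^\xi)$ when $\tau_C$ is finite,
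\begin{equation}\label{eq:log}
\int_0^\infty\psi_C(p_t^\xi,\xi)\,dt=
\begin{cases}\log(1+\tau_C(p,\xi)),&\xi\notin\Lambda_C,\\0,&\xi\in\Lambda_C.\end{cases}
\end{equation}
By convexity of $C$, a geodesic segment $(p_t)_{0\le t\le v}$ in $C^\varepsilon$ satisfies $d(p_t,C)\le K(e^{-t}+e^{t-v})$. Hence
\begin{equation}\label{eq:visit}
\int_0^v(1-\chi_C(p_t))\,dt\le K.
\end{equation}

If $d(p,q)\le2$ and $\beta=\beta_\xi(p,q)$, then $d(p^\xi_{t+\beta},q^\xi_t)\le Ke^{-t}d(p,q)$ for $t\ge0$. So $\tau_C(p,\xi)$ and $\tau_C(q,\xi)$ are both infinite or differ by at most $Kd(p,q)$. It follows that
\begin{equation}\label{eq:lipschitz}
|\psi_C(p,\xi)-\psi_C(q,\xi)|\le\frac{K\,d(p,q)}{1+\tau_C(p,\xi)}\qquad\text{if }d(p,q)\le2.
\end{equation}
In particular, $\phi$ is Lipschitz in $p$, uniformly in $\xi$.

\medskip\noindent\textbf{Step 2.} \emph{The measure.}
For $\xi\in\Lambda_C$, the integral $E(p,\xi):=\int_0^\infty\phi(p_t^\xi,\xi)\,dt$ is finite, by \eqref{eq:log} and \eqref{eq:visit}. Put
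\[
\mu_p:=\sum_{C\in\cC}e^{-E(p,\cdot)}\nu_p^C,\qquad\text{so that }\gamma_*\mu_p=\mu_{\gamma p}.
\]
We claim that $\mu_o$ is finite if $L$ is large. In this step $K$ does not depend on $L$.

Before its final entry into $C^\varepsilon$, the ray from $o$ to $\xi\in\Lambda_C$ visits $k\ge0$ other neighbourhoods, for times $v_1,\dots,v_k$. Before, between and after these visits it spends times $u_0,\dots,u_k\ge\varepsilon$ outside all the neighbourhoods. By \eqref{eq:log} and \eqref{eq:visit},
\[
e^{-E(o,\xi)}\le\prod_{j=0}^ke^{-Lu_j}\prod_{j=1}^k\frac K{(1+v_j)^2}.
\]
Let the \emph{code} of $\xi$ consist of the integer parts of the $u_j$ and $v_j$, the $k+1$ neighbourhoods entered, and the tiles containing the $2k+1$ points of entry and exit.

Given its initial tile, an outside stretch with $\lfloor u_j\rfloor=n$ has at most $Ke^n$ possible final tiles. Each tile is adjacent to boundedly many neighbourhoods. Given its initial tile and its neighbourhood, a visit with $\lfloor v_j\rfloor=n$ has at most $Ke^{\delta n}$ possible final tiles, by the orbit count for $\Gamma_C$.

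Fix a code, and a point $q$ in its last tile. The mass of $\nu_q^C$ is at most $K$, and $\beta_\xi(o,q)\ge\sum_j\lfloor v_j\rfloor-K$ for every $\xi$ with this code. So these points have $\nu_o^C$-measure at most $K\exp(-\delta\sum_j\lfloor v_j\rfloor)$. Summing over all codes gives
\[
\mu_o(\Sone)\le K\sum_{k\ge0}\Big(K\sum_{n\ge0}e^{n-L\max(n,\varepsilon)}\Big)^{k+1}\Big(K\sum_{n\ge0}\frac1{(1+n)^2}\Big)^k.
\]
The first bracket tends to zero as $L\to\infty$, which proves the claim.

Fix such an $L$ and put $\mu:=\mu_o$. This measure is finite, non-atomic and quasi-invariant. It has full support because $\Gamma$ acts minimally. It is not ergodic, since the invariant sets $\bigcup_{C\in\cC_+}\Lambda_C$ and $\bigcup_{C\in\cC_-}\Lambda_C$ are disjoint and have positive measure.

\medskip\noindent\textbf{Step 3.} \emph{The Radon--Nikodym derivatives.}
By construction, $d\mu_q/d\mu_p(\xi)=e^{c_\xi(p,q)}$, where, with $\beta=\beta_\xi(p,q)$,
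\begin{gather*}
c_\xi(p,q):=\delta\beta+\int_0^\beta\phi(p_t^\xi,\xi)\,dt+\int_0^\infty\Theta_t(\xi)\,dt,\\
\Theta_t(\xi):=\phi(p^\xi_{t+\beta},\xi)-\phi(q_t^\xi,\xi).
\end{gather*}
Since $\phi$ is Lipschitz in its first variable, this formula makes sense for all $\xi\in\Sone$. It defines an additive cocycle in $(p,q)$, and
\begin{equation}\label{eq:cocycle}
|c_\xi(p,q)|\le Kd(p,q),\qquad c_\xi(p,p_T^\xi)\ge\delta T\quad(T\ge0).
\end{equation}

\begin{lemma}\label{lem:logholder}
For fixed $p$ and $q$, the function $\xi\mapsto c_\xi(p,q)$ is log-H\"older.
\end{lemma}

\begin{proof}
We first show that if $\xi$ and $\xi'$ are seen from a point $z$ at an angle at most $e^{-s}$, with $s\ge1$, then for each $C$
\begin{equation}\label{eq:dichotomy}
|\psi_C(z,\xi)-\psi_C(z,\xi')|\le Ke^{-s/2}\quad\text{or}\quad\min\{\tau_C(z,\xi),\tau_C(z,\xi')\}\ge s/2-K.
\end{equation}
We may assume that $z\in C^\varepsilon$. The integrals of $\chi_C$ along the two rays up to time $s/2$ differ by at most $Ke^{-s/2}$. If both rays have left $C^\varepsilon$ by then, they never return, and the first alternative holds. Otherwise one of the integrals is at least $s/2-K$ by \eqref{eq:visit}, and the second alternative holds. In both cases $|\psi_C(z,\xi)-\psi_C(z,\xi')|\le K/s$.

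By the cocycle property we may assume that $d(p,q)\le1$. Let $\xi$ and $\xi'$ be at distance $e^{-n}$, with $n$ large. By the last estimate, the first two terms of $c_\xi(p,q)$ change by at most $K/n$ when $\xi$ is replaced by $\xi'$. Since $|\Theta_t|\le Ke^{-t}$, the part $t>n/2$ of the last integral changes by at most $Ke^{-n/2}$.

For $t\le n/2$, write $y:=p^\xi_{t+\beta}$ and $z:=q^\xi_t$. Replacing $\xi$ by $\xi'$ moves these points by at most $Ke^{-n/2}$. So, up to an error $Ke^{-n/2}$,
\[
\Theta_t(\xi)-\Theta_t(\xi')=2\sum_C\big(\psi_C(y,\xi)-\psi_C(z,\xi)-\psi_C(y,\xi')+\psi_C(z,\xi')\big),
\]
and at most two terms of the sum are nonzero. From $y$ and from $z$, the points $\xi$ and $\xi'$ are seen at an angle at most $Ke^{-n/2}$. If the first alternative in \eqref{eq:dichotomy} holds at both $y$ and $z$, the term is at most $Ke^{-n/4}$ in absolute value. If the second holds at one of them, then \eqref{eq:lipschitz} and $d(y,z)\le Ke^{-t}$ bound the term by $Ke^{-t}/n$. Integrating over $[0,n/2]$ gives $K(ne^{-n/4}+1/n)\le K/n$.
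\end{proof}

\noindent\textbf{Step 4.} \emph{Change of coordinates.}
Parametrize the circle by $\mu$-length. Since $\mu(\gamma I)=\mu_{\gamma^{-1}o}(I)$ for each arc $I$, every $\gamma\in\Gamma$ becomes a $C^1$ diffeomorphism, with derivative $\exp c_\xi(o,\gamma^{-1}o)$ at $\xi$. The new action is minimal and is not Lebesgue ergodic.

Given $\xi$ and $T$, choose $\gamma$ with $d(\gamma^{-1}o,o_T^\xi)\le\diam D$. By \eqref{eq:cocycle}, the new derivative of $\gamma$ at $\xi$ is at least $e^{\delta T-K}$. So the action is locally expanding.

The same $\gamma$ maps the arc $I$ of visual length $e^{-T}$ centred at $\xi$ onto an arc whose visual length, and hence whose $\mu$-measure, is bounded below. By \eqref{eq:cocycle} again, $\mu(I)\ge e^{-KT}$ for $T\ge1$. Thus the visual coordinate is a H\"older function of the new one. By Lemma \ref{lem:logholder}, the derivatives are log-H\"older in the new coordinate as well. \qed

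\section{Some questions}\label{sec:questions}

\subsection{Non-uniform expansion}
Theorems \ref{thm:main} and \ref{thm:ae} leave one intermediate case, which we have not been able to decide. Barrientos and Fakhari \cite[Theorem C]{BF} settle it for conformal maps.

\begin{question}
Let $\cF\subseteq\diff^{1+\alpha}(M)$ be finite and generate a minimal group. Suppose that almost every $x_0$ has an orbit-branch $x_n=f_n(x_{n-1})$, with $f_n\in\cF$, such that
\[
\liminf_{n\to\infty}\frac1n\sum_{j=1}^n\log m(D_{x_{j-1}}f_j)>0.
\]
Is the group ergodic?
\end{question}

This hypothesis is stronger than $\lambda_{\exp}>0$, because the co-norm is supermultiplicative. The argument of Section \ref{sec:blender} does not apply, since the branch may depend on $x_0$ in a merely measurable way.

\subsection{Necessity of expansion}
Among locally expanding groups, Theorem \ref{thm:main} characterizes stable ergodicity. We do not know whether expansion is itself forced in dimension one.

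\begin{question}
Is every stably ergodic group of $C^{1+\alpha}$ circle diffeomorphisms locally expanding?
\end{question}

\end{document}
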